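\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Len}{\operatorname{Len}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cdim}{\operatorname{Cdim}}
\newcommand{\chain}[1]{\langle #1\rangle}

\title[Integrability thresholds for hyperbolicity]{Integrability thresholds for hyperbolicity under measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponents for which hyperbolicity passes along every $(L^p,L^q)$ measure equivalence coupling: it does so exactly when $p=\infty$ and $q\ge1$. For cobounded couplings with $q=\infty$, any $p>1$ above the conformal dimension of the boundary is enough, and this bound is sharp. We also show that, for every finite $p$, the free group of rank two is $L^p$ orbit equivalent to a group that is not hyperbolic.
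\end{abstract}

\maketitle

\section{Introduction}

Hyperbolicity is preserved by quasi-isometry but not by measure equivalence. For $n\ge3$, a cocompact lattice in $\mathrm{Isom}(\mathbb H^n)$ is hyperbolic and a non-cocompact one is not, and Shalom proved that the natural coupling between them is $L^p$-integrable for all $p<n-1$ \cite{Sha00}. This raises the problem of how integrable a coupling has to be in order to preserve hyperbolicity. Real hyperbolic lattices were studied by Bader, Furman and Sauer \cite{BFS13}, free groups by Bowen \cite{Bow17}, and sufficient conditions for general hyperbolic groups were found by Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLT}.

Our first result solves the problem for Lebesgue exponents. A coupling from $\Gamma$ to $\Lambda$ is called $(L^p,L^q)$ if the $\Lambda$-lengths of the generators of $\Gamma$ are in $L^p$ and the $\Gamma$-lengths of the generators of $\Lambda$ are in $L^q$. Precise definitions are in Section \ref{sec:defs}. All groups are finitely generated.

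\begin{theorem}\label{thm:main}
For $p,q\in(0,\infty]$, the following are equivalent:
\begin{enumerate}
\item every group that receives an $(L^p,L^q)$ coupling from a hyperbolic group is hyperbolic;
\item every group that receives an $(L^p,L^q)$ coupling from the free group $F_2$ is hyperbolic;
\item $p=\infty$ and $q\ge1$.
\end{enumerate}
\end{theorem}

Finite values of $p$ become possible for \emph{cobounded} couplings, which include orbit equivalences and the lattice couplings above. It is shown in \cite{DKLT} that a cobounded $(L^p,L^\infty)$ coupling from a hyperbolic group $\Gamma$ preserves hyperbolicity once $p$ is large in terms of the hyperbolicity constant and the growth rate of a Cayley graph of $\Gamma$. We replace that bound by the Ahlfors regular conformal dimension $\Cdim(\partial\Gamma)$.

\begin{theorem}\label{thm:cdim}
Let $\Gamma$ be a non-elementary hyperbolic group and let $1<p<\infty$. Suppose that $p>\Cdim(\partial\Gamma)$, or that $p=\Cdim(\partial\Gamma)$ and the conformal dimension is attained. If there is a cobounded $(L^p,L^\infty)$ coupling from $\Gamma$ to $\Lambda$, then $\Lambda$ is hyperbolic.
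\end{theorem}

This matches Shalom's examples exactly, including the endpoint.

\begin{corollary}\label{cor:lattice}
Let $\Gamma$ be a cocompact lattice in $\mathrm{Isom}(\mathbb H^n)$, where $n\ge3$. All groups that receive a cobounded $(L^p,L^\infty)$ coupling from $\Gamma$ are hyperbolic if and only if $p\ge n-1$.
\end{corollary}

The negative half of Theorem \ref{thm:main} comes from the following examples.

\begin{theorem}\label{thm:examples}
Let $d\ge2$. There exist:
\begin{enumerate}
\item an orbit equivalence coupling from $F_2$ to $\Z^d*\Z$ that is $(L^p,L^q)$ for all $p<d$ and $q<\infty$;
\item a coupling from $F_2$ to $\Z^d*\Z$ that is $(L^p,L^\infty)$ for all $p<d$;
\item an orbit equivalence coupling from $F_2$ to $\Z^2*\Z$ that is $(L^\infty,L^q)$ for all $q<1$.
\end{enumerate}
\end{theorem}

In Shalom's examples the hyperbolic group varies with $p$, whereas here it is fixed. Parts (1) and (2) show that neither the $L^\infty$ assumption nor coboundedness can be removed from Theorem \ref{thm:cdim}, however large $p$ is.

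\begin{remark}
The group $\Z^2*\Z$ is finitely presented, hence accessible. So Theorem \ref{thm:examples}(1) contradicts the statement in \cite{Bow17} that an accessible group integrably orbit equivalent to a free group is virtually free. We have not identified the step of that proof which is affected, and only note that the one-ended free factor in our example is amenable. Nothing from \cite{Bow17} is used below. The construction, in Sections \ref{sec:sliding} and \ref{sec:trees}, is elementary and does not depend on our other results.
\end{remark}

\subsection{On the proofs of Theorems \ref{thm:main} and \ref{thm:cdim}}
We use the chain complex from the paper of Milizia, Petrosyan, Sisto and Vankov \cite{MPSV}, which builds on work of Gersten. They work with real chains on arbitrary tuples of vertices, filtered by diameter, and detect hyperbolicity through the duality between filling norms and $\ell^\infty$-cocycles. Such chains suit our problem because they can be pushed forward by any map, and the maps given by a coupling are not coarsely Lipschitz.

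The criterion of \cite{MPSV} assumes a finite homological isoperimetric function, which we do not know in advance for $\Lambda$. We use all levels of the filtration at once, and charge each triple the square of its diameter. Pairing with an explicit $\ell^\infty$-cocycle shows that subquadratic fillings in this sense force hyperbolicity. This is a variant of Gromov's subquadratic criterion \cite{Gro87}; for related uses of pairs of Lipschitz functions see \cite{Wen08}.

To fill a loop in $\Lambda$, we send it to $\Gamma$ by a random map, straighten it to a geodesic polygon, fill the polygon, and map back. The difficulty is that the polygon may run through places where the map back to $\Lambda$ stretches a great deal. An inequality of Gehring--Hayman type bounds this stretching by a maximal function along the original loop. The conformal dimension enters when we estimate that maximal function.

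\subsection{Organisation}
Section \ref{sec:filling} contains the filling criterion, and Section \ref{sec:weights} the estimates in hyperbolic groups. In Section \ref{sec:couplings} we combine them to prove the positive results. The examples are constructed in Section \ref{sec:examples}.

\section{A filling criterion for hyperbolic graphs}\label{sec:filling}

\subsection{Chains and fillings}
Let $X$ be a connected graph with path metric $d$. We write $C_i(X)$ for the real vector space spanned by $(i+1)$-tuples of vertices, with the usual boundary operator. This is the complex of \cite[Section 2]{MPSV}, except that we take chains to be alternating, so that $(x,y)=-(y,x)$. Every $1$-cycle $z$ bounds a cone, and we set
\[
\Fill(z)=\inf\Big\{\sum_\tau|a_\tau|\diam(\tau)^2\ :\ \partial\sum_\tau a_\tau\tau=z\Big\},
\]
where the sums are finite and $\tau$ runs over triples. This quantity is subadditive.

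For a sequence of vertices $P=(x_0,\dots,x_n)$, put
\[
\chain P=\sum_{i=1}^n(x_{i-1},x_i),\qquad \Len(P)=\sum_{i=1}^nd(x_{i-1},x_i).
\]
We call $P$ \emph{closed} if $x_0=x_n$, and a \emph{path} if consecutive terms are adjacent.

\begin{lemma}\label{lem:quadratic}
Every sequence $P=(x_0,\dots,x_n)$ satisfies
\[
\Fill\big(\chain P-(x_0,x_n)\big)\le4\Len(P)^2.
\]
\end{lemma}

\begin{proof}
We induct on $n$, the case $n\le1$ being trivial. Let $L=\Len(P)$, and take the least $i\ge1$ with $\Len(x_0,\dots,x_i)\ge L/2$. The sequences $P'=(x_0,\dots,x_{i-1})$ and $P''=(x_i,\dots,x_n)$ have length at most $L/2$. The cycle to be filled equals
\[
\big(\chain{P'}-(x_0,x_{i-1})\big)+\big(\chain{P''}-(x_i,x_n)\big)+\partial(x_0,x_{i-1},x_i)+\partial(x_0,x_i,x_n).
\]
Each of the four summands contributes at most $L^2$.
\end{proof}

\subsection{From fillings to hyperbolicity}

\begin{prop}\label{prop:criterion}
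Suppose that for every $\varepsilon>0$, all sufficiently long closed paths $P$ in $X$ satisfy $\Fill(\chain P)\le\varepsilon\Len(P)^2$. Then $X$ is hyperbolic.
\end{prop}

A \emph{$t$-detour} is a path that stays at distance at least $t$ from some vertex of a geodesic joining its endpoints. The next lemma is a form of a theorem of Bonk \cite{Bon96}. We prove it by cutting corners, as in \cite[III.H.2.9]{BH99}.

\begin{lemma}\label{lem:detour}
If $X$ is not hyperbolic, then there are $t$-detours of length at most $28t$ for arbitrarily large integers $t$.
\end{lemma}

\begin{proof}
Take a geodesic triangle with corners at vertices $x,y,o$. Let $t$ be the least integer such that every vertex on a side is within $t$ of another side. We can make $t$ as large as we like, and may assume that a vertex $z\in[x,y]$ is at distance exactly $t$ from $L=[x,o]\cup[o,y]$.

If $d(x,z)\le2t$, put $a=a'=x$. Otherwise take $a\in[x,z]$ with $d(a,z)=2t$, and $a'\in L$ with $d(a,a')\le t$. Define $b,b'$ in the same way using $y$. The geodesics $[a,a']$ and $[b,b']$ stay at distance at least $t$ from $z$, and $a',b'$ are within $3t$ of $z$. If $a'$ and $b'$ both lie on $[x,o]$, or both lie on $[o,y]$, or if $d(z,o)\le10t$, then they are joined in $L$ by a path of length at most $26t$. This gives the required detour from $a$ to $b$, so assume that none of these holds.

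Suppose that $a'\in[o,y]$ and $b'\in[x,o]$. Then $a\ne x$ and $b\ne y$, so $d(a,b)=4t$. Adding the inequalities
\begin{align*}
d(x,b')+d(b',o)&\le d(x,a')+d(a',o),\\
d(y,a')+d(a',o)&\le d(y,b')+d(b',o)
\end{align*}
gives $2d(a,b)\le4t$, which is impossible. Hence $a'\in[x,o]$ and $b'\in[o,y]$.

Take $c\in[a',o]$ with $d(a',c)=7t$, and a vertex $c'$ on another side with $d(c,c')\le t$. Note that $4t\le d(z,c)\le10t$. If $c'\in[o,y]$, the path through $a,a',c,c',b',b$ is a $t$-detour of length at most $24t$. If $c'\in[x,y]$, then $d(x,c')\ge d(x,a')+6t>d(x,z)$. So $z\in[a,c']$, and the path through $a,a',c,c'$ is a $t$-detour of length at most $9t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Suppose that $X$ is not hyperbolic. For arbitrarily large $t$, Lemma \ref{lem:detour} gives a closed path $P$ with $2t\le\Len(P)\le56t$. It consists of a geodesic that starts at a vertex $x$ and passes through a vertex $z$, followed by a path at distance at least $t$ from $z$. Define
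\[
F_1(v)=d(x,v),\qquad F_2(v)=\max\{0,t-d(z,v)\},
\]
and consider the alternating $1$-cochain
\[
\theta(v,w)=\tfrac12\big(F_2(v)+F_2(w)\big)\big(F_1(w)-F_1(v)\big).
\]
It vanishes along the detour. Along the geodesic it computes the area of a triangle of base $2t$ and height $t$. Thus $\theta(\chain P)=t^2$.

For a triple $\tau$, the number $|\theta(\partial\tau)|$ is the area of the Euclidean triangle spanned by the image of $\tau$ under $(F_1,F_2)$. Both functions are $1$-Lipschitz, so this area is at most $\diam(\tau)^2$. In other words, the coboundary of $\theta$ is an $\ell^\infty$-cocycle whose norm at scale $R$ is at most $R^2$. Evaluating it on fillings gives $\Fill(\chain P)\ge t^2\ge\Len(P)^2/56^2$, contrary to the hypothesis.
\end{proof}

\section{Weights on hyperbolic groups}\label{sec:weights}

In this section $\Gamma$ is a hyperbolic group with a fixed finite generating set. We write $|v|$ for word length and $(v|w)_o$ for the Gromov product. Fix an integer $\delta\ge1$ such that geodesic triangles are $\delta$-thin and
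\[
(v|w)_o\ge\min\{(v|x)_o,(x|w)_o\}-\delta\qquad\text{for all }o,v,w,x\in\Gamma.
\]
For a function $u$ on $\Gamma$ and a path $P=(v_0,\dots,v_n)$, let $u[P]=\sum_{i=0}^nu(v_i)$.

\subsection{A maximal inequality along geodesics}

\begin{definition}
A function $\rho\colon\Gamma\to(0,\infty)$ is \emph{admissible} if for every $r$ there is $c>0$ such that $\rho[P]\ge c$ for every path $P$ whose endpoints $v,w$ satisfy $(v|w)_1\le r$. The associated \emph{maximal function} of $u\colon\Gamma\to[0,\infty)$ is
\[
Mu(v)=\sup_{g\in\Gamma}\rho(g^{-1}v)\,u(g)\in[0,\infty].
\]
\end{definition}

The constant function $1$ is admissible, and $M$ always commutes with left translations. The following is a maximal-function version of the Gehring--Hayman inequality of \cite{BHK01}.

\begin{prop}\label{prop:GH}
For every admissible $\rho$ there is a constant $C$ such that
\[
u[G]\le C\cdot Mu[P]
\]
whenever $u\colon\Gamma\to[0,\infty)$, $G$ is a geodesic, and $P$ is a path with the same endpoints.
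\end{prop}

\begin{proof}
Write $G=(g_0,\dots,g_l)$ and $D=2\delta+1$. The function $\pi(v)=(v|g_l)_{g_0}$ is $1$-Lipschitz, and $\pi(g_i)=i$. The triangle inequality gives
\[
(v|g_0)_{g_i}\ge i-\pi(v),\qquad (w|g_l)_{g_i}\ge\pi(w)-i.
\]
So if $\pi(v)\le i-D$ and $\pi(w)\ge i+D$, then
\[
0=(g_0|g_l)_{g_i}\ge\min\{D,(v|w)_{g_i}\}-2\delta,
\]
and therefore $(v|w)_{g_i}\le2\delta$.

For $D\le i\le l-D$, let $P_i$ be a minimal subpath of $P$ from $\{\pi\le i-D\}$ to $\{\pi\ge i+D\}$. For the other indices, let $P_i$ consist of an endpoint of $P$ within distance $D$ of $g_i$. By admissibility in the first case and positivity of $\rho$ in the second, $\rho[g_i^{-1}P_i]\ge c$ for some $c>0$ depending only on $\rho$ and $\delta$. Hence $c\,u(g_i)\le Mu[P_i]$. All terms of $P_i$ satisfy $|\pi-i|\le D+1$, so each term of $P$ belongs to at most $2D+3$ of the $P_i$. Summing over $i$ completes the proof.
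\end{proof}

\subsection{From the boundary to admissible functions}
A metric on $\partial\Gamma$ is \emph{Ahlfors $p$-regular} if there is a finite Borel measure for which balls of radius $r\le\diam\partial\Gamma$ have measure comparable to $r^p$. The number $\Cdim(\partial\Gamma)$ is the infimum of those $p$ for which such a metric exists that is quasisymmetric to a visual metric. Raising a metric to a power less than $1$ shows that every $p>\Cdim(\partial\Gamma)$ occurs.

The next lemma adapts a standard construction on hyperbolic fillings; see \cite{BP03}, and \cite{BS18} for the role of weak $\ell^p$ bounds.

\begin{lemma}\label{lem:weak}
Suppose that $\Gamma$ is non-elementary, and that $\partial\Gamma$ has an Ahlfors $p$-regular metric $d_1$ quasisymmetric to a visual metric $d_0$. Then there are an admissible $\rho$ and a constant $C$ such that
\[
\#\{v\in\Gamma:\rho(v)>t\}\le Ct^{-p}\qquad\text{for all }t>0.
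\]
\end{lemma}

\begin{proof}
Implied constants depend only on the Cayley graph and the two metrics. We have $d_0(\xi,\xi')\asymp e^{-a(\xi|\xi')_1}$ for some $a>0$. Quasisymmetry means that an upper bound on a ratio $d_i(\xi,\xi')/d_i(\xi,\xi'')$ for one metric gives an upper bound on the same ratio for the other.

Each $v\in\Gamma$ lies on a bi-infinite geodesic, and one of its endpoints $\xi_v$ satisfies $(v|\xi_v)_1\ge|v|-O(1)$. The metric $d_0$ is Ahlfors regular \cite{Coo93}, hence uniformly perfect. So there is $\zeta_v\in\partial\Gamma$ with $d_0(\xi_v,\zeta_v)\asymp e^{-a|v|}$. Put $\rho(v)=d_1(\xi_v,\zeta_v)$.

If $v$ and $v'$ are adjacent, then $(\xi_v|\xi_{v'})_1\ge|v|-O(1)$, and quasisymmetry gives $d_1(\xi_v,\xi_{v'})\lesssim\rho(v)$. Hence every path $P$ from $v$ to $w$ satisfies $d_1(\xi_v,\xi_w)\lesssim\rho[P]$. Suppose that $(v|w)_1\le r$. If $|v|$ and $|w|$ are both large compared with $r$, then $(\xi_v|\xi_w)_1\le r+O(1)$, and compactness of $\partial\Gamma$ bounds $d_1(\xi_v,\xi_w)$ from below. Otherwise $v$ or $w$ lies in a finite set depending on $r$, on which $\rho$ has a positive minimum. So $\rho$ is admissible.

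Let $V_t=\{v:t<\rho(v)\le2t\}$, and consider the $d_1$-balls of radius $t/2$ about the points $\xi_v$, for $v\in V_t$. If the balls for $v$ and $w$ meet, then $\xi_w$ and $\zeta_w$ are within $d_1$-distance $3\rho(v)$ of $\xi_v$. They are therefore within $d_0$-distance $O(e^{-a|v|})$ of $\xi_v$. It follows that $|w|\ge|v|-O(1)$ and $(\xi_v|\xi_w)_1\ge|v|-O(1)$. By symmetry $|w|=|v|+O(1)$. Thus $(v|w)_1\ge|v|-O(1)$, and $v$ and $w$ are at bounded distance.

The balls consequently have bounded overlap, and Ahlfors regularity gives $\#V_t\lesssim t^{-p}$. Summing over $t,2t,4t,\dots$ gives the estimate.
\end{proof}

\subsection{Images of geodesic triangles}
Let $R=3\delta+3$, and write $B(g,R)$ for the closed ball in $\Gamma$.

\begin{lemma}\label{lem:triangle}
Let $b$ be any map from $\Gamma$ to the vertices of a connected graph, and let $u(g)=\diam b(B(g,R))$. If $G_1,G_2,G_3$ are the cyclically oriented sides of a geodesic triangle in $\Gamma$, then
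\[
\Fill\Big(b_*\sum_{i=1}^3\chain{G_i}\Big)\le6\sum_{i=1}^3u^2[G_i].
\]
\end{lemma}

\begin{proof}
At each corner, pair the $k$-th vertices of the two incident sides, for all integers $k$ up to the Gromov product at that corner. Paired vertices are within $\delta$ of each other. This writes $\sum\chain{G_i}$ as a sum of quadrilaterals and one hexagon, all of diameter at most $R$. A quadrilateral bounds two triples, and the hexagon bounds four.

Assign the $k$-th quadrilateral at the initial corner of $G_i$ to the $k$-th vertex of $G_i$, and assign the hexagon to any one of its vertices. Each term $g$ of each side receives at most six triples, and their images have diameter at most $u(g)$.
\end{proof}

\section{Couplings that preserve hyperbolicity}\label{sec:couplings}

\subsection{Definitions}\label{sec:defs}
Let $\Gamma$ and $\Lambda$ have finite symmetric generating sets $S_\Gamma,S_\Lambda$, with left-invariant word metrics $d_\Gamma,d_\Lambda$. We ignore null sets throughout.

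A \emph{coupling from $\Gamma$ to $\Lambda$} is a non-zero standard measure space $(\Omega,\mu)$ with commuting free measure-preserving actions of the two groups, together with fundamental domains $X_\Gamma$ and $X_\Lambda$ of finite measure. We normalise $\mu(X_\Gamma)=1$, and write $\E$ for the integral over $X_\Gamma$. Each $\omega\in\Omega$ determines maps $f_\omega\colon\Lambda\to\Gamma$ and $b_\omega\colon\Gamma\to\Lambda$ by
\[
h^{-1}\omega\in f_\omega(h)X_\Gamma,\qquad g^{-1}\omega\in b_\omega(g)X_\Lambda.
\]
Up to inversion these are the usual cocycles. For $g,g'\in\Gamma$ and $h,h'\in\Lambda$,
\begin{equation}\label{eq:equiv}
f_{gh\omega}(hh')=gf_\omega(h'),\qquad b_{gh\omega}(gg')=hb_\omega(g').
\end{equation}
Hence the functions
\[
\ell_\Lambda(\omega)=\max_{s\in S_\Gamma}d_\Lambda(b_\omega(1),b_\omega(s)),\qquad
\ell_\Gamma(\omega)=\max_{s\in S_\Lambda}d_\Gamma(f_\omega(1),f_\omega(s))
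\]
are invariant under $\Lambda$ and $\Gamma$ respectively.

\begin{definition}
The coupling is $(L^p,L^q)$ if $\ell_\Lambda\in L^p(X_\Lambda)$ and $\ell_\Gamma\in L^q(X_\Gamma)$. It is \emph{cobounded} if $X_\Gamma\subseteq FX_\Lambda$ for a finite set $F\subseteq\Lambda$. It is an \emph{orbit equivalence coupling} if $X_\Gamma=X_\Lambda$.
\end{definition}

For $\omega\in X_\Gamma$ and $h\in\Lambda$, put $\omega_h=f_\omega(h)^{-1}h^{-1}\omega$. The map $\omega\mapsto\omega_h$ is induced by $h^{-1}$ on $\Gamma\backslash\Omega\cong X_\Gamma$, so it preserves the measure on $X_\Gamma$. By \eqref{eq:equiv},
\begin{equation}\label{eq:stat}
f_\omega(hh')=f_\omega(h)f_{\omega_h}(h'),\qquad b_\omega(f_\omega(h)g)=hb_{\omega_h}(g).
\end{equation}

\subsection{The general statement}
Assume that $\Gamma$ is hyperbolic, and fix an admissible function $\rho$. For each $g\in\Gamma$ fix a geodesic $\gamma_g$ from $1$ to $g$. With $R$ as in Lemma \ref{lem:triangle}, and for $K\ge0$, define
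\[
u_\omega(g)=\diam b_\omega(B(g,R)),\qquad u_{\omega,K}=u_\omega\mathbf 1_{\{u_\omega>K\}}.
\]
For $\omega\in X_\Gamma$, let
\[
W_K(\omega)=\sum_{s\in S_\Lambda}Mu_{\omega,K}\big[\gamma_{f_\omega(s)}\big].
\]
Both positive results are special cases of the following.

\begin{prop}\label{prop:transfer}
If $\E W_0<\infty$ and $\E W_K\to0$ as $K\to\infty$, then $\Lambda$ is hyperbolic.
\end{prop}

\begin{proof}
We verify the hypothesis of Proposition \ref{prop:criterion}. Fix positive integers $T,m,K$. Let $P=(h_0,\dots,h_n)$ be a closed path in $\Lambda$ with $n\ge m$, and let $\omega\in X_\Gamma$. Put
\[
S_K=\sum_{i=0}^{n-1}W_K(\omega_{h_i}),\qquad
E_T=\sum_{i=0}^{n-1}\big(W_0\mathbf 1_{\{W_0>T\}}\big)(\omega_{h_i}),
\]
and define $S_0$ in the same way. Their expectations are $n$ times those of $W_K$, $W_0\mathbf 1_{\{W_0>T\}}$ and $W_0$.

Join $f_\omega(h_i)$ to $f_\omega(h_{i+1})$ by a translate of one of the chosen geodesics. By \eqref{eq:stat}, the sum of $Mu_{\omega,K}$ along this segment is at most $W_K(\omega_{h_i})$. So Proposition \ref{prop:GH} shows that, for $i<i'$, every geodesic $G$ from $f_\omega(h_i)$ to $f_\omega(h_{i'})$ satisfies
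\begin{equation}\label{eq:GH}
u_\omega[G]\le C\sum_{k=i}^{i'-1}W_0(\omega_{h_k}),\qquad u_{\omega,K}[G]\le CS_K.
\end{equation}

Cut $P$ into $m$ non-trivial arcs of length at most $2n/m$, at vertices $y_0,\dots,y_m=y_0$. Let $x_j=f_\omega(y_j)$, and let $G_j$ be a geodesic from $x_{j-1}$ to $x_j$. Let $L_j$ be the closed sequence that follows $P$ from $y_{j-1}$ to $y_j$, then follows $b_\omega(G_j)$ backwards, and then returns to $y_{j-1}$. The connecting terms cancel in pairs, so
\[
\chain P=\sum_{j=1}^m\chain{L_j}+(b_\omega)_*\sum_{j=1}^m\chain{G_j}.
\]
We fill the two sums separately.

Let $U_j=d_\Lambda(y_j,b_\omega(x_j))$. We have $\Len(b_\omega(G_j))\le u_\omega[G_j]$, so
\[
\Len(L_j)\le2n/m+U_{j-1}+U_j+u_\omega[G_j].
\]
Apply \eqref{eq:GH}, and separate the terms with $W_0\le T$ from the rest. The triangle inequality in $\R^m$ gives
\[
\Big(\sum_{j=1}^m\Len(L_j)^2\Big)^{1/2}\le\frac{2(1+CT)n}{\sqrt m}+CE_T+2\sum_{j=1}^mU_j.
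\]
By Lemma \ref{lem:quadratic}, $\Fill(\sum\chain{L_j})^{1/2}$ is at most twice this quantity.

For the second sum, draw geodesics from $x_0$ to each $x_j$. This cuts the polygon into $m$ geodesic triangles. By \eqref{eq:GH}, each of their sides $G$ satisfies
\[
u_\omega^2[G]\le Ku_\omega[G]+\big(u_{\omega,K}[G]\big)^2\le CKS_0+C^2S_K^2.
\]
By Lemma \ref{lem:triangle}, the second sum therefore contributes at most $18m(CKS_0+C^2S_K^2)$.

Altogether, for almost every $\omega$,
\[
\Fill(\chain P)^{1/2}\le C'Z+4\sum_{j=1}^mU_j,
\qquad Z=\frac{Tn}{\sqrt m}+E_T+\sqrt{mKS_0}+\sqrt m\,S_K,
\]
where $C'$ depends only on $C$. The left-hand side does not depend on $\omega$, so we may choose $\omega$ as we please.

By \eqref{eq:stat}, each $U_j$ has the same distribution as the finite random variable $|b_\omega(1)|$. So $\sum U_j\le\sqrt n$ with probability greater than $1/2$ once $n$ is large, uniformly in $P$. Also $Z\le2\E Z$ with probability at least $1/2$. Choosing $\omega$ in both events gives
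\[
\Fill(\chain P)^{1/2}\le2C'\,\E Z+4\sqrt n.
\]
Since $\E\sqrt{S_0}\le\sqrt{n\E W_0}$, we conclude that
\[
\limsup_{n\to\infty}\sup_{\Len(P)=n}\frac{\Fill(\chain P)^{1/2}}{n}
\le2C'\Big(\frac T{\sqrt m}+\E\big(W_0\mathbf 1_{\{W_0>T\}}\big)+\sqrt m\,\E W_K\Big).
\]
Let $K\to\infty$, then $m\to\infty$, and finally $T\to\infty$. The right-hand side tends to $0$, as required.
\end{proof}

\subsection{From integrability to hyperbolicity}

\begin{proof}[Proof of $(3)\Rightarrow(1)$ in Theorem \ref{thm:main}]
Take $\rho=1$. Since $\ell_\Lambda$ is bounded, there is $K_0$ with $u_\omega\le K_0$ for almost every $\omega$. Then $W_0\le K_0|S_\Lambda|(\ell_\Gamma+1)$, which is integrable, and $W_K=0$ for $K\ge K_0$. Proposition \ref{prop:transfer} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cdim}]
Take $\rho$ from Lemma \ref{lem:weak}. For $g\in\Gamma$, the set $g^{-1}X_\Lambda$ is again a fundamental domain for $\Lambda$. So every $\Lambda$-invariant measurable set $A$ satisfies
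\begin{equation}\label{eq:cob}
\mu(gA\cap X_\Lambda)=\mu(A\cap X_\Lambda),\qquad
\mu(gA\cap X_\Gamma)\le|F|\,\mu(A\cap X_\Lambda),
\end{equation}
where $X_\Gamma\subseteq FX_\Lambda$.

The function $u(\omega)=u_\omega(1)$ is $\Lambda$-invariant, and $u_\omega(g)=u(g^{-1}\omega)$. We have $u(\omega)\le2\sum_{|g|<R}\ell_\Lambda(g^{-1}\omega)$, so $u\in L^p(X_\Lambda)$ by the first part of \eqref{eq:cob}. Thus
\[
\varepsilon_K=\int_{X_\Lambda\cap\{u>K\}}u^p\,d\mu
\]
is finite and tends to $0$. For $v\in\Gamma$ and $t>0$, the second part of \eqref{eq:cob} gives
\begin{align*}
\mu\{\omega\in X_\Gamma:Mu_{\omega,K}(v)>t\}
&\le|F|\int_{X_\Lambda\cap\{u>K\}}\#\{g:\rho(g^{-1}v)u(\omega)>t\}\,d\mu(\omega)\\
&\le C|F|\,\varepsilon_Kt^{-p}.
\end{align*}
The left-hand side is also at most $1$. As $p>1$, integrating over $t$ gives
\[
\E\,Mu_{\omega,K}(v)\le\frac p{p-1}\big(C|F|\varepsilon_K\big)^{1/p}.
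\]
Finally, if $\ell_\Gamma\le L$, then $W_K(\omega)\le|S_\Lambda|\sum_{|v|\le L}Mu_{\omega,K}(v)$. Both hypotheses of Proposition \ref{prop:transfer} follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattice}]
The boundary of $\Gamma$ is quasisymmetric to the round sphere $S^{n-1}$, which attains its conformal dimension $n-1>1$. So Theorem \ref{thm:cdim} covers $p\ge n-1$.

For the converse, let $\Lambda$ be a non-cocompact lattice. It contains $\Z^2$, so it is not hyperbolic. Let $\Gamma$ and $\Lambda$ act on $\Omega=\mathrm{Isom}(\mathbb H^n)$ by left and right translations, with fundamental domains lying over Dirichlet domains. Then $X_\Gamma$ is relatively compact, so $\ell_\Gamma$ is bounded and the coupling is cobounded. By \cite[Section 3]{Sha00}, $\ell_\Lambda\in L^p(X_\Lambda)$ for all $p<n-1$.
\end{proof}

\section{Couplings with the free group}\label{sec:examples}

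In this section $\Gamma=F_2=\langle s,t\rangle$ and $\Lambda=\Z^d*\langle t\rangle$, with their standard generators. We write $|v|$ for the $\ell^1$-norm of $v\in\Z^d$.

Suppose that both groups act freely on a probability space $Y$, preserving the measure and with the same orbits. Each orbit carries metrics $d_\Gamma(y,gy)=|g|$ and $d_\Lambda(y,hy)=|h|$. Let $\Omega\subseteq Y\times Y$ be the orbit relation with its natural measure, with $\Lambda$ acting on the first coordinate and $\Gamma$ on the second. Take $X_\Lambda$ to be the diagonal, and $X_\Gamma=\{(y,\phi y)\}$, where $\phi\colon Y\to Y$ is any Borel map sending each point into its own orbit. The length functions of this coupling are
\begin{equation}\label{eq:lengths}
\ell_\Lambda(y,y)=\max_{g\in S_\Gamma}d_\Lambda(y,gy),\qquad
\ell_\Gamma(y,\phi y)=\max_{h\in S_\Lambda}d_\Gamma(\phi y,\phi(hy)).
\end{equation}
When $\phi$ is the identity, it is an orbit equivalence coupling.

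\subsection{From spanning trees to free actions}\label{sec:sliding}
Let $Z=\Z_2^d$, where $\Z_2$ denotes the $2$-adic integers, and let $\lambda$ be its Haar probability measure. The group $\Z^d$ acts freely on $Z$ by translation.

\begin{definition}
A \emph{parent map of degree at most $k$} is an at most $k$-to-one Borel map $\pi\colon Z\to Z$ without periodic points, such that $\pi(z)-z\in\Z^d$ and the edges $\{z,\pi(z)\}$ connect almost every $\Z^d$-orbit.
\end{definition}

A circuit of such edges would be a finite $\pi$-invariant set. So the edges form a spanning tree of each orbit, and we write $d_\pi$ for its metric. The next lemma turns this tree into a free action by sliding edges, a device familiar from the theory of cost \cite{Gab00}.

\begin{lemma}\label{lem:slide}
Let $\pi$ be a parent map of degree at most $k$. Then $\Gamma$ and $\Lambda$ have free measure-preserving actions on a probability space $Y$, with the same orbits and the same action of $t$. Moreover, there is a $\Z^d$-equivariant measure-preserving map $Y\to Z$, $y\mapsto z$, such that
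\[
d_\Lambda(y,sy)\le|\pi(z)-z|+k,\qquad d_\Gamma(y,vy)\le k\,d_\pi(z,z+v)\quad(v\in\Z^d).
\]
\end{lemma}

\begin{proof}
Let $C_j$ be the set of points with exactly $j$ preimages. Since $\pi$ is piecewise a translation, $\sum_jj\lambda(C_j)=1$. So we can partition $Z$ into Borel sets $C_{j,i}$, for $1\le j\le k$ and $i\in\Z/j\Z$, with $C_{j,0}=C_j$ and $\lambda(C_{j,i})=\lambda(C_j)$. We discard the null ones.

Let $Y$ be the space of functions $y\colon\Lambda\to Z$ such that, for all $h\in\Lambda$ and $v\in\Z^d$,
\[
y(vh)=y(h)+v,\qquad y(h)\in C_{j,i}\iff y(th)\in C_{j,i+1}.
\]
The group $\Lambda$ acts by $(h'y)(h)=y(hh')$, and we put $z=y(1)$.

The cosets $\Z^dh$, joined by the edges $\{h,th\}$, form a tree. We define a random $y$ by choosing $y(1)$ uniformly and moving outwards in this tree. Whenever we enter a new coset at an element $h$, we choose $y(h)$ independently and uniformly in the prescribed set $C_{j,i}$. This determines $y$ on that coset.

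Starting from an element of $\Z^d$ instead of $1$ gives the same law, because $\lambda$ is translation invariant. So does starting from $t$: in both procedures the pair $(y(1),y(t))$ is uniform in $C_{j,i}\times C_{j,i+1}$, where $(j,i)$ has probability $\lambda(C_j)$. Hence the law is $\Lambda$-invariant. If $h\notin\Z^d$, the conditional law of $y(h)$ given $y(1)$ has no atoms. It follows that $y(h)\ne y(1)$ almost surely for every $h\ne1$, so the action is free.

Lift $\pi$ to $Y$ by $\pi(y)=(\pi(z)-z)y$. Number the preimages of each point of $C_j$ from $0$ to $j-1$ in a Borel way, and let $i(y)$ be the number given to $z$. Define
\[
sy=t^{i(y)}\pi(y).
\]
If $y'(1)\in C_{j,i}$ with $0\le i<j$, then $sy=y'$ has exactly one solution, namely the $i$-th preimage of $t^{-i}y'$ under $\pi$. Thus $s$ is a bijection. It is given piecewise by elements of $\Lambda$, so it preserves the measure.

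The edges $\{y,\pi(y)\}$ and $\{y,ty\}$ form a spanning tree of each $\Lambda$-orbit. Collapsing every $\langle t\rangle$-orbit to a point leaves a tree. This quotient graph is unchanged if each edge $\{y,\pi(y)\}$ is replaced by $\{y,sy\}$. Therefore the edges $\{y,sy\}$ and $\{y,ty\}$ also form a spanning tree. This says that $s$ and $t$ generate a free action of $F_2$ with the same orbits as $\Lambda$. The two estimates follow from $0\le i(y)\le k-1$.
\end{proof}

\subsection{Two spanning trees}\label{sec:trees}
Write $z\in Z$ as $\sum_{i\ge0}2^iz_i$, with digits $z_i\in\{0,1\}^d$. Two points lie in the same \emph{$j$-box} if their digits agree in all positions $i\ge j$. Looking at residues modulo $2^j$ shows that, for $v\in\Z^d$,
\begin{equation}\label{eq:box}
\lambda\{z: z\text{ and }z+v\text{ lie in different $j$-boxes}\}\le|v|2^{-j}.
\end{equation}
Our first tree is a version of the tree of dyadic cubes.

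\begin{proof}[Proof of Theorem \ref{thm:examples}(1)]
Discard the orbit of $0$, and define the \emph{level} of $z$ to be the least $l$ with $z_l\ne0$. Fix a non-zero digit $e$. If $z$ has level $l$, let $\pi(z)$ be obtained by replacing the digits $z_l,z_{l+1}$ with $0,e$. This raises the level by one, so $\pi$ has no periodic points, and $\pi$ is at most $4^d$-to-one.

We have $|\pi(z)-z|\le d\,2^{l+2}$, while the level is at least $l$ with probability $2^{-dl}$. Hence $|\pi(z)-z|$ is in $L^p$ for all $p<d$.

If $z$ has level less than $j$, then after at most $j$ steps it reaches the point with digits $0,\dots,0,e,z_{j+1},z_{j+2},\dots$. So two such points in the same $j$-box are joined by a path of at most $2j$ edges. By \eqref{eq:box},
\begin{equation}\label{eq:tail}
\lambda\{z:d_\pi(z,z+v)>2j\}\le(|v|+2)2^{-j}.
\end{equation}
Thus $\pi$ is a parent map, and $d_\pi(z,z+v)$ is in $L^q$ for all $q<\infty$. Now apply Lemma \ref{lem:slide} and \eqref{eq:lengths}, with $\phi$ the identity.
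\end{proof}

The second tree is modelled on the recursive spanning trees of grids in \cite{AKPW95}.

\begin{proof}[Proof of Theorem \ref{thm:examples}(3)]
Let $d=2$. Define $\pi$ by subtracting $1$ from the coordinate of smaller $2$-adic valuation, or from the first coordinate in case of a tie. Then $\pi$ is at most two-to-one, it has no periodic points, and $|\pi(z)-z|=1$.

Unless both coordinates are divisible by $2^j$, the one that is decreased is not divisible by $2^j$. Hence every point reaches the corner of its $j$-box in fewer than $2^{j+1}$ steps. By \eqref{eq:box},
\[
\lambda\{z:d_\pi(z,z+v)>2^{j+2}\}\le|v|2^{-j}.
\]
So $\pi$ is a parent map, and $d_\pi(z,z+v)$ is in $L^q$ for all $q<1$. We conclude as before.
\end{proof}

\subsection{Changing the fundamental domain}
We now make $\ell_\Gamma$ bounded in the first example, by extending a Lipschitz map with values in a tree.

\begin{proof}[Proof of Theorem \ref{thm:examples}(2)]
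Take the actions on $Y$ from part (1), with $k=4^d$. By \eqref{eq:tail},
\begin{equation}\label{eq:exp}
\int_Z2^{d_\pi(z,z+v)/4}\,d\lambda(z)\le C(1+|v|).
\end{equation}
Write $h\ne1$ in reduced form as $v_rt^{\epsilon_r}\cdots v_1t^{\epsilon_1}v_0$, with $v_i\in\Z^d$ and $\epsilon_i=\pm1$. Then $|h|=r+\sum|v_i|$. Put $z^0=y(1)$ and $z^i=y(t^{\epsilon_i}v_{i-1}\cdots t^{\epsilon_1}v_0)$. Lemma \ref{lem:slide} gives
\[
d_\Gamma(y,hy)\le r+k\sum_{i=0}^rd_\pi(z^i,z^i+v_i).
\]
By the construction of the measure on $Y$, the law of $z^i$ given $z^0,\dots,z^{i-1}$ is uniform on one of finitely many sets of positive measure. Its density is therefore bounded. Applying \eqref{eq:exp} successively, we find $C_1$ such that
\[
\int_Y2^{d_\Gamma(y,hy)/(4k)}\,dy\le C_1^{|h|}\qquad\text{for all }h\ne1.
\]
There are at most $(2d+2)^n$ elements of length $n$. By Markov's inequality and a union bound, for a large enough integer $L$ the set
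\[
Y_0=\{y:d_\Gamma(y,hy)\le L|h|\text{ for all }h\in\Lambda\}
\]
has positive measure. Replace $Y$ by the invariant subset $\Lambda Y_0$.

Each orbit is a locally finite tree for the metric $d_\Gamma$. Using balls in this tree, define
\[
T(y)=\bigcap_{y'\in Y_0\cap\Lambda y}B\big(y',L\,d_\Lambda(y,y')\big).
\]
These balls meet pairwise by the definition of $Y_0$. By the Helly property for subtrees, $T(y)$ is a non-empty finite subtree.

Suppose that $d_\Lambda(y_1,y_2)=1$ and $w\in T(y_1)$. Then $B(w,L)$ meets each of the balls defining $T(y_2)$, so it meets $T(y_2)$. Hence $T(y_1)$ and $T(y_2)$ are at Hausdorff distance at most $L$.

Let $c_i$ be the centre of $T(y_i)$, which is a vertex or the midpoint of an edge, and let $r_i$ be its radius. In a tree, the greatest distance from a point $x$ to a point of $T(y_i)$ is $d_\Gamma(x,c_i)+r_i$. Therefore $d_\Gamma(c_1,c_2)+r_2\le r_1+L$, and likewise with the indices exchanged. It follows that $d_\Gamma(c_1,c_2)\le L$.

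Among the vertices within $1/2$ of the centre of $T(y)$, let $\phi y$ be the one closest to $y$. The map $\phi$ is Borel, and \eqref{eq:lengths} gives $\ell_\Gamma\le L+1$. The function $\ell_\Lambda$ does not depend on $\phi$, so it is still in $L^p$ for all $p<d$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
We have shown that $(3)\Rightarrow(1)$, and $(1)\Rightarrow(2)$ is clear. Suppose that (3) fails. If $p<\infty$, apply Theorem \ref{thm:examples}(2) with $d>\max\{p,1\}$. If $q<1$, apply Theorem \ref{thm:examples}(3). In both cases $F_2$ has an $(L^p,L^q)$ coupling to a group containing $\Z^2$, so (2) fails.
\end{proof}

\begin{remark}
Two questions are not decided here. In Theorem \ref{thm:examples}(1) the group $\Lambda$ depends on $p$, and we do not know whether hyperbolicity is preserved by couplings that are $(L^p,L^p)$ for all finite $p$ at once. Our examples also use free product decompositions, and we do not know whether a single finite $p$ suffices when $\Gamma$ is a given one-ended hyperbolic group.
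\end{remark}

\end{document}
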